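\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\title[Uniform Stability Theorems for the Weyl Problem]{Uniform Stability Theorems for the Weyl Problem of Convex Surfaces in Hyperbolic 3-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rigidity of convex surfaces in hyperbolic 3-space is stable with absolute constants. A $(1+\eps)$-bi-Lipschitz map between the boundaries of two convex bodies lies within distance $\eta$ of a $(1+\eta)$-bi-Lipschitz map of the ambient space, where $\eta=C/\log(1/\eps)$, and this order is optimal. The bodies may be compact of arbitrary diameter, may have circle-type ideal boundaries with countably many components, or may have ideal boundaries of zero area on which the map is quasiconformal. In the absence of thin necks, $\eta$ improves to a power of $\eps$. As a consequence, we obtain an effective form of Thurston's conjecture on the induced metric of the convex core, with constants independent of the topology, the injectivity radius, and the distance to the Fuchsian locus. The proof uses a fixed point count for nearest point retractions and an estimate of Haar measure in the isometry group.
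\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $(\HH,d)$ be hyperbolic 3-space and let $\Sp$ be its ideal sphere. By a \emph{convex body} we mean a closed convex set $X\subsetneq\HH$ with nonempty interior; it need not be compact or smooth. Write $X^\infty\subset\Sp$ for its ideal boundary and $d_X$ for the intrinsic path metric of $\partial X\subset\HH$, which is infinite between different components. A closed subset of $\Sp$ is of \emph{circle type} if its components are round disks and points. Quasiconformal maps are allowed to reverse orientation.

The uniqueness part of the Weyl problem asks when $(\partial X,d_X)$ determines $X$. Pogorelov \cite{Pog} proved that it does for compact bodies. Zhao \cite{Zhao1} proved that it does among bodies whose ideal boundary is of circle type with countably many components, as conjectured by Luo and Wu \cite{LW}. We consider the corresponding question of stability.

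\begin{problem}\label{prob}
If the boundaries of two convex bodies are almost isometric, are the bodies related by an almost isometry of $\HH$, with an error that does not depend on the bodies?
\end{problem}

\begin{definition}
A homeomorphism $F:\partial X\to\partial Y$ is a \emph{local $\eps$-isometry} if
\[
|d_Y(Fx,Fx')-d_X(x,x')|\le\eps
\]
whenever one of these two distances is at most $1$. It is \emph{admissible} if one of the following holds.
\begin{enumerate}
\item[(A)] $X^\infty$ and $Y^\infty$ are of circle type and have countably many components.
\item[(B)] $X^\infty$ has zero area, and $F$ extends continuously to $X^\infty$ by the restriction of a quasiconformal homeomorphism $f$ of $\Sp$ with $f(X^\infty)=Y^\infty$.
\end{enumerate}
\end{definition}

A $(1+\eps)$-bi-Lipschitz homeomorphism is a local $\eps$-isometry. For compact bodies admissibility is automatic. No bound on the dilatation of $f$ is assumed in (B). Our main theorem answers Problem~\ref{prob} and finds the exact order of the error.

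\begin{theorem}\label{thm:main}
There are absolute constants $\eps_0,C,c>0$ with the following properties. Let $0<\eps\le\eps_0$ and set
\[
\eta=\frac{C}{\log(1/\eps)}.
\]
\begin{enumerate}
\item For every admissible local $\eps$-isometry $F:\partial X\to\partial Y$, there is a $(1+\eta)$-bi-Lipschitz homeomorphism $\Phi$ of $\HH$ such that
\[
d(\Phi x,Fx)\le\eta\qquad\text{for all }x\in\partial X.
\]
The extension of $\Phi$ to $\Sp$ is $(1+\eta)$-quasiconformal and maps $X^\infty$ onto $Y^\infty$.
\item There is an admissible $(1+\eps)$-bi-Lipschitz map $F$ for which every $L$-bi-Lipschitz homeomorphism of $\HH$ at bounded distance from $F$ has $L\ge1+c/\log(1/\eps)$.
\end{enumerate}
\end{theorem}

The logarithm comes only from twisting in thin necks. To make this precise, let $B(x,r)$ denote the closed hyperbolic ball, and define the \emph{width} of $X$ at $x\in\partial X$ by
\[
w(x)=\min_{\ell}\ \max\{d(z,\ell):z\in X\cap B(x,1)\},
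\]
where $\ell$ ranges over the geodesics through $x$. Thus $w(x)$ is small only where $X$ is close to a line. Being close to a plane does not make it small.

\begin{theorem}\label{thm:holder}
There are absolute constants $\alpha,\eps_0,C>0$ such that every admissible local $\eps$-isometry $F:\partial X\to\partial Y$ with $0<\eps\le\eps_0$ has the following properties.
\begin{enumerate}
\item $|d(Fx,Fx')-d(x,x')|\le C\eps^\alpha$ whenever one of these two ambient distances is at most $100$.
\item If $w\ge w_0$ on $\partial X$ and $\eps^\alpha\le\eps_0w_0^2$, then Theorem~\ref{thm:main}(1) holds with $\eta=C\eps^\alpha/w_0^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
In part (1), the points $x$ and $x'$ may be arbitrarily far apart on the surface, and may even lie on different components. Our proof gives $\alpha=1/5184$; we do not determine the best exponent. Two-dimensional convex sets are not treated, although the estimates stay uniform as a body degenerates to one.
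\end{remark}

\subsection{Background and applications}

For closed convex surfaces in $\R^3$, the stability problem goes back to Cohn-Vossen. Volkov \cite{Vol} gave a H\"older estimate with exponent $1/24$ for surfaces of bounded diameter. Prosanov \cite{Pro} discusses that proof and establishes the rigidity of compact Fuchsian manifolds with convex boundary. A bound on the diameter is harmless in $\R^3$, where one can rescale. In $\HH$ it is a real restriction, because large convex surfaces carry the conformal geometry of planar domains.

For noncompact bodies, Luo, Luo, and Rao \cite{LLR} proved rigidity when the ideal boundary has zero length, and Zhao \cite{Zhao1} allowed disk components. Both proofs reduce to Pogorelov's Euclidean theorem by means of the Pogorelov map, which needs an exact isometry in order to preserve convexity. The existence of circle-type realizations was reduced to Koebe's conjecture in \cite{LW,Zhao2}, and a proof of that conjecture has been announced in \cite{OAI}.

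The same questions arise for Kleinian groups. Thurston conjectured that a convex cocompact hyperbolic 3-manifold $M$ is determined by the induced metric on the boundary of its convex core $C(M)$. Dular and Schlenker \cite{DS} have recently proved this, together with infinitesimal rigidity off the Fuchsian locus. Their estimates hold on compact subsets of the non-Fuchsian part of a fixed deformation space. The classical source of absolute constants is the theorem of Sullivan and Epstein--Marden \cite{EM}. It loses a fixed factor, so it cannot give a distortion close to $1$, and it has no uniform analogue for compressible boundary \cite{BC}. Our construction is equivariant, and it gives a single estimate for all topological types.

\begin{theorem}\label{thm:klein}
There are absolute constants $\alpha,\eps_0,C>0$ with the following property. Let $M$ and $M'$ be orientable convex cocompact hyperbolic 3-manifolds of infinite volume whose convex cores have nonempty interior. Suppose that a homeomorphism $C(M)\to C(M')$ is $(1+\eps)$-bi-Lipschitz on the boundary, where $0<\eps\le\eps_0$. Then its homotopy class contains a $(1+\eta)$-bi-Lipschitz homeomorphism $M\to M'$, where
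\[
\eta=C\eps^\alpha\ \text{ if $\partial C(M)$ is incompressible},\qquad
\eta=\frac{C}{\log(1/\eps)}\ \text{ in general}.
\]
\end{theorem}

Bonsante, Danciger, Maloni, and Schlenker \cite{BDMS} studied a version of Thurston's conjecture without a group. The convex hull $C(J)$ of a quasicircle $J$ is bounded by two hyperbolic planes, which are glued at infinity by a quasisymmetric map. They showed that every quasisymmetric map occurs, and asked whether it determines $J$. The next statement shows that $J$ depends on its gluing map in a uniformly H\"older way.

\begin{corollary}\label{cor:qc}
Let $J$ and $J'$ be non-round quasicircles and let $0<\eps\le\eps_0$. If a $(1+\eps)$-bi-Lipschitz homeomorphism $\partial C(J)\to\partial C(J')$ extends continuously to a homeomorphism $J\to J'$, then the latter is the restriction of a $(1+C\eps^\alpha)$-quasiconformal homeomorphism of $\Sp$.
\end{corollary}

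We use no earlier rigidity theorem for convex surfaces. Letting $\eps\to0$ recovers, for sets with nonempty interior, Pogorelov's theorem in $\HH$, \cite[Theorem 1.1]{Zhao1}, and the uniqueness theorem of \cite{DS}. The contribution of this paper is the uniform estimate.

\subsection{Idea of the proof and organization of the paper}

Move $Y$ by an isometry $g$. Call $x\in\partial X$ a coincidence if $gFx$ lies on an outward normal ray of $X$ at $x$, or if $x$ lies on an outward normal ray of $gY$ at $gFx$. Coincidences are fixed points of compositions of $gF$, or its inverse, with nearest point retractions. These retractions contract strictly, so each cluster of coincidences has index $+1$, provided that no point is almost fixed by $gF$. A degree computation then shows that there are at most two clusters. The isometries $g$ that violate the proviso form a set of small Haar measure, however large the surface is. On the other hand, if $F$ changes one ambient distance by too much, we find a ball of isometries $g$ with three clusters. This proves Theorem~\ref{thm:holder}(1).

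Next we approximate $F$ by a slowly varying family of isometries. In a thin neck the rotation about the axis is undetermined, and we spread it along the length of the neck. Transporting the family along normal rays gives a quasiconformal map of $\Sp$ with small dilatation, from which we construct $\Phi$.

Index arguments for rigidity go back to Cauchy and Cohn-Vossen. The device of creating too many fixed points by a M\"obius normalization is taken from the work of He and Schramm on circle domains \cite{HS}. Our treatment of the ideal boundary follows Schramm's transboundary length--area method \cite{Sch}, which was brought to convex surfaces in \cite{LW}.

Section~\ref{sec:prelim} collects estimates for convex bodies and extends $F$ to infinity. Section~\ref{sec:coinc} counts coincidences. Section~\ref{sec:local} constructs the family of isometries, and Section~\ref{sec:proof} completes the proofs.

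\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line, and $\eps$ is always sufficiently small. Let $G$ be the group of orientation-preserving isometries of $\HH$. For $k\in G$ and $o\in\HH$, put
\[
|k|_o=\max\{d(p,kp):p\in B(o,1)\}.
\]
For $k$ near the identity, moving $o$ a bounded distance changes $|k|_o$ by a bounded factor. We write $\Omega_X=\Sp\setminus X^\infty$ and $\Sigma_X=\partial X\cup X^\infty$. In the Klein model, $\Sigma_X$ is the boundary of the compact Euclidean convex set $\overline X$. It is a topological sphere, and we give it the boundary orientation.

\subsection{Convex bodies and nearest point retractions}

We recall some facts from \cite{EM}. The nearest point retraction $\pi_A$ onto a closed convex set $A$ extends continuously to $\HH\cup\Sp$. It fixes $A^\infty$ and maps all other points into $A$. The fiber over $x\in\partial A$ is the union of the closed \emph{outward normal rays} at $x$, which are the rays that leave $A$ perpendicularly to a supporting plane at $x$. Along any curve $\gamma$ in $\HH$, the speeds satisfy
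\begin{equation}\label{eq:speed}
|(\pi_A\circ\gamma)'|\le\frac{|\gamma'|}{\cosh d(\gamma,A)}.
\end{equation}
If $a(t)$ is a unit speed outward normal ray at $x$ and $z\in A$, the law of cosines gives $\cosh d(a(t),z)\ge\cosh t\,\cosh d(x,z)$. Hence
\begin{equation}\label{eq:push}
\log\cosh t\le d(a(t),z)-d(x,z)\le t.
\end{equation}

\begin{lemma}\label{lem:far}
If $d(o,\pi_Az)\le200$ and $|k|_o\le c$, then $d(\pi_Akz,\pi_Az)\le C|k|_o$, however far the point $z\in\HH$ is from $A$.
\end{lemma}

\begin{proof}
The isometry $k$ is the time-one map of a Killing field $V$ with $|V(p)|\le C|k|_oe^{d(o,p)}$. Let $z_t$ be the trajectory of $z$. Since $d(o,z_t)\le d(o,\pi_Az_t)+d(z_t,A)$, inequality \eqref{eq:speed} bounds the speed of $\pi_Az_t$ by $C|k|_oe^{d(o,\pi_Az_t)}$. For small $c$, this curve stays in $B(o,201)$ for $0\le t\le1$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:count}
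Let $X$ be a convex body and let $0<\tau\le s\le1$.
\begin{enumerate}
\item For $x\in\partial X$, the set $\partial X\cap B(x,s)$ is covered by at most $C(s/\tau)^2$ sets of $d_X$-diameter less than $\tau$. In particular, its connected subsets have $d_X$-diameter at most $Cs$.
\item If $o\in X$ and $N\subset\partial X$ is $\tau$-separated for $d_X$, then
\[
\sum_{x\in N}e^{-2d(o,x)}\le C\tau^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A=X\cap B(x,3s)$. The map $\pi_A$ sends $\partial B(x,3s)$ onto $\partial A$ and does not increase lengths. Cover this sphere by $C(s/\tau)^2$ disks of intrinsic diameter less than $\tau$. If the image of such a disk meets $B(x,s)$, then it lies in $\partial A\cap B(x,2s)\subset\partial X$. For the last assertion take $\tau=s$.

(2) Let $T=\{1\le d(\cdot,X)\le3\}$. Suppose that a ray from $o$ first meets $T$ at $p$. Along the ray, let $u$ be the hyperbolic sine of the signed distance from the supporting plane perpendicular to $[\pi_Xp,p]$. Then $u''=u$, $u(0)\le0$, and $u=\sinh1$ at $p$. It follows that $u'\ge u$, so the ray spends length at most $3$ in $T$. In polar coordinates this gives
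\[
\int_Te^{-2d(o,\cdot)}\,d\vol\le C.
\]
For $x\in N$, let $x^*$ lie at distance $2$ along an outward normal ray at $x$. The balls $B(x^*,1)$ lie in $T$, and by (1) their multiplicity is at most $C\tau^{-2}$. Integrating over them proves the claim.
\end{proof}

\subsection{Extension to the ideal boundary}

In case (A), let $\{D_j\}$ be the disk components of $X^\infty$. In case (B), let this family be empty. Put $\Lambda=X^\infty\setminus\bigcup_j\Int D_j$, so that $\partial X\cup\Lambda$ is the closure of $\partial X$.

\begin{proposition}\label{prop:ext}
An admissible local $\eps$-isometry extends to a homeomorphism $F:\Sigma_X\to\Sigma_Y$ that maps each $D_j$ onto a round disk. The graph of $F|_\Lambda$ has zero two-dimensional Hausdorff measure in $\Sp\times\Sp$.
\end{proposition}

\begin{proof}
In case (B), only the last assertion needs proof. In a plane chart, cover $\Lambda$ by non-overlapping dyadic squares $Q$ of small total area. Quasiconformality gives $(\diam fQ)^2\le C_f\operatorname{area}(fQ)$, and $f$ is absolutely continuous with respect to area \cite{Ahl}. Hence $\sum_Q(\diam Q+\diam fQ)^2$ can be made arbitrarily small.

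In case (A), use the Poincar\'e ball, with $0$ in the interiors of $X$ and $Y$. Diameters in this proof are Euclidean. Radial projection identifies $\Sigma_X$ and $\Sigma_Y$ with $\Sp$. Collapsing each component of $X^\infty$ turns $\Sigma_X$ into the end compactification of $\partial X$, and $F$ extends to a homeomorphism of end compactifications; see \cite[Lemma 4.1]{Zhao1}. Write $E'$ for the component of $Y^\infty$ corresponding to a component $E$ of $X^\infty$. For any $K\subset\Sigma_X$, put
\[
K'=F(K\cap\partial X)\cup\bigcup_{E\cap K\ne\varnothing}E'.
\]
The collapsing maps are closed and have connected fibers. Therefore this operation, and the analogous one for $F^{-1}$, preserve connectedness.

Fix $p\in\Lambda$, and let $D$ be the component containing it. Take a maximal $\frac12$-separated set $\{x_i\}$ in $(\partial X,d_X)$. Let $\mathscr S$ be the countable family consisting of the intrinsic balls of radius $\frac12$ about the $x_i$ and the components $E\ne D$. The points $Fx_i$ are $\frac14$-separated for $d_Y$. Using Lemma~\ref{lem:count}(2) for the balls, and area for the disks, we obtain
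\[
\sum_{S\in\mathscr S}(\diam S')^2<\infty,\qquad
\sum_{S\in\mathscr S_s}\min\{\diam S,s\}^2\le Cs^2,
\]
where $\mathscr S_s$ consists of the members that meet $\{|z-p|\le s\}$. For the second estimate, apply the lemma with $o=(1-s)p\in X$; a ball in $\mathscr S_s$ has diameter at most $Cse^{-d(o,x_i)}$.

Let $L(r)$ be the sum of $\diam S'$ over the $S$ that meet $\{|z-p|=r\}$. By the Cauchy--Schwarz inequality,
\[
\int_0^sL(r)\,dr\le Cs\Big(\sum_{S\in\mathscr S_s}(\diam S')^2\Big)^{1/2}=o(s).
\]
Thus $L(r)\to0$ along a sequence $r\to0$.

Fix an arc $I\subset\partial X$ and a small $r$ in this sequence. Choose a neighborhood $U\subset\{|z-p|<r\}$ of $p$ in $\Sigma_X$ with $U\setminus D$ connected. The level set $\{|z-p|=r\}$ separates $I$ from $U\setminus D$ in the topological plane $\Sigma_X\setminus D$. Since the plane is unicoherent, some component $K$ of this level set also separates them. Then $K'$ separates $F(I)$ from $F(U\cap\partial X)$ in $\Sigma_Y\setminus D'$. As $K'$ is connected and covered by the sets counted in $L(r)$, we have $\diam K'\le L(r)$.

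Under the radial identification, $K'$ lies in a small round disk $V$. The complement of $D'\cup V$ is connected and meets $F(I)$. Hence $F(U\cap\partial X)\subset V$. This proves that $F$ has a limit at $p$.

The same argument applies to $F^{-1}$. So $F$ extends to a homeomorphism of the closures, which takes points to points and circles to circles. Extend it over each $D_j$ by coning. The result is continuous because only finitely many disks exceed any given diameter. The graph over $\Lambda$ is a countable union of points and graphs of circle homeomorphisms, and each of the latter has finite length.
\end{proof}

From now on, $F$ is an admissible local $\eps$-isometry, extended as above. After composing with a reflection, we assume that $F:\Sigma_X\to\Sigma_Y$ preserves orientation.

\subsection{Two results from function theory}

\begin{lemma}[Circle index lemma]\label{lem:circle}
An orientation-preserving homeomorphism between closed round disks $D,D'\subset\Sp$ with no fixed point on $\partial D$ has nonnegative fixed point index in $D$.
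\end{lemma}

\begin{proof}
If $D\cup D'\ne\Sp$, both disks lie in a plane chart, and this is \cite[Lemma 2.2]{HS}. Otherwise, extend the map to a homeomorphism of $\Sp$. It sends $\Sp\setminus D$ to the disjoint set $\Sp\setminus D'$. All its fixed points therefore lie in $D$, and their total index is $2$.
\end{proof}

\begin{theorem}[Teichm\"uller; see {\cite[Chapter III]{Ahl}}]\label{thm:teich}
An orientation-preserving $K$-quasiconformal map of the sphere fixing $0,1,\infty$ moves every other point by at most $\log K$ in the hyperbolic metric of $\mathbb C\setminus\{0,1\}$. In particular, it moves every point by at most $C\log K$ in the spherical metric.
\end{theorem}

\section{Coincidence points and ambient distances}\label{sec:coinc}

\subsection{Counting coincidences}

\begin{definition}
Let $g\in G$. A point $x\in\partial X$ is a \emph{$g$-coincidence} if
\[
\pi_X(gFx)=x\quad\text{(first kind)}\qquad\text{or}\qquad\pi_{gY}(x)=gFx\quad\text{(second kind)}.
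\]
Its \emph{height} is $d(x,gFx)$. Put $\tau=10\eps^{1/3}$. We call $g$ \emph{regular} if $d(x,gFx)>\tau$ for all $x\in\partial X$ and $gF$ has no fixed point in $\Lambda$.
\end{definition}

If $0<\sigma\le1$ and $d(p,X)\ge\sigma$, then \eqref{eq:speed} gives
\begin{equation}\label{eq:contract}
d(F\pi_Xq,F\pi_Xp)\le\Big(1-\frac{\sigma^2}{10}\Big)d(q,p)+\eps\qquad\text{for }q\in B(p,\sigma/2).
\end{equation}
The same estimate holds for $F^{-1}\pi_Y$.

\begin{proposition}\label{prop:two}
If $g$ is regular, then all $g$-coincidences lie in the union of two balls of radius $\tau/100$.
\end{proposition}

\begin{proof}
Replacing $F$ and $Y$ by $gF$ and $gY$, we may take $g$ to be the identity. Work in the Klein model. Extend $\pi_X$ to a map $\R^3\setminus\Int\overline X\to\Sigma_X$ by setting $\pi_X(p)=\pi_X(p/|p|)$ for $|p|\ge1$, and do the same for $Y$. Choose a continuous function $\lambda:\Sigma_X\to[1,2]$ that exceeds $1$ exactly on $\bigcup_j\Int D_j$. Define vector fields
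\begin{align*}
u(p)&=p-\lambda(\pi_Xp)\,F\pi_Xp &&\text{on }\R^3\setminus\Int\overline X,\\
v(q)&=\lambda(F^{-1}\pi_Yq)\,q-F^{-1}\pi_Yq &&\text{on }\R^3\setminus\Int\overline Y.
\end{align*}
For $x\in\Sigma_X$ we have $v(Fx)=-u(x)$. This vector is nonzero, by regularity where $\lambda(x)=1$ and by comparing norms where $\lambda(x)>1$. Since $F$ preserves orientation and the antipodal map of $\Sp$ has degree $-1$,
\[
\deg(v|_{\Sigma_Y})=-\deg(u|_{\Sigma_X}).
\]
Both fields have degree $1$ on large spheres. The total indices of their zero sets therefore satisfy
\begin{equation}\label{eq:two}
\operatorname{ind}u+\operatorname{ind}v=\big(1-\deg(u|_{\Sigma_X})\big)+\big(1-\deg(v|_{\Sigma_Y})\big)=2.
\end{equation}

We now list the zeros. Neither field vanishes on the unit sphere, and $v$ does not vanish outside it. The zeros of $u$ outside it are the points $\lambda(\xi)\xi$ with $\xi\in\Int D_j$ and $F\xi=\xi$. By compactness, only finitely many $j$ occur. In polar coordinates over $\Int D_j$, the map $p\mapsto p-u(p)$ is $(\xi,t)\mapsto(F\xi,\lambda(\xi))$. The index of these zeros is thus the fixed point index of $F$ in $D_j$, which is nonnegative by Lemma~\ref{lem:circle}.

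The zeros of $u$ in $\HH$ form a compact set. They are the points $p=Fx$, where $x=\pi_Xp$ is a coincidence of the first kind, and they satisfy $d(p,X)>\tau$. By \eqref{eq:contract}, every zero within distance $\tau/2$ of such a $p$ is within distance $10\eps/\tau^2=\tau/100$ of it. Choose a maximal $\tau/2$-separated set of zeros $p_i$. The balls $B(p_i,\tau/8)$ are disjoint and contain all zeros of $u$ in $\HH$. Again by \eqref{eq:contract}, the map $F\pi_X$ sends each of these balls into its interior. The balls are Euclidean convex sets, so each contributes index $1$.

The zeros of $v$ are the coincidences of the second kind, and the same argument applies to them. By \eqref{eq:two}, there are at most two balls in total. Since $\pi_X$ is $1$-Lipschitz, the proposition follows.
\end{proof}

The next lemma is the reason that our constants do not depend on the size of $X$. Fix a Haar measure $\mu$ on the unimodular group $G$.

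\begin{lemma}\label{lem:haar}
For all $o\in X$ and $g\in G$,
\[
\mu\{k\in G:d(o,ko)\le1\text{ and $kg$ is not regular}\}\le C\tau.
\]
\end{lemma}

\begin{proof}
Let $N$ be a maximal $\tau$-separated subset of $(\partial X,d_X)$. If $kgF$ moves some point of $\partial X$ by at most $\tau$, then $d(k^{-1}x,gFx)\le4\tau$ for some $x\in N$.

Fix $x$. Under $\mu$, the point $y=k^{-1}x$ is distributed according to volume. Given $y$, the point $k^{-1}o$ is uniformly distributed on the sphere of radius $d(o,x)$ about $y$. The part of a sphere inside $B(o,1)$ has bounded area. Hence
\[
\mu\{k:d(o,ko)\le1,\ d(k^{-1}x,gFx)\le4\tau\}\le C\tau^3e^{-2d(o,x)}.
\]
By Lemma~\ref{lem:count}(2), the sum over $N$ is at most $C\tau$.

For ideal fixed points, use the visual metric from $o$. The maps $k$ under consideration are uniformly Lipschitz. Moreover, for fixed $\zeta\in\Sp$, the point $k\zeta$ is uniformly distributed on $\Sp$. Thus a piece of the graph of $gF|_\Lambda$ of diameter $s$ produces a fixed point of $kgF$ only for a set of $k$ of measure at most $Cs^2$. By Proposition~\ref{prop:ext}, the $k$ for which $kgF$ has a fixed point in $\Lambda$ form a null set.
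\end{proof}

\begin{lemma}\label{lem:persist}
There is an absolute constant $c_1>0$ with the following property. Let $\tau\le\sigma\le1$, and let $x\in B(o,110)$ be a $g$-coincidence of height at least $\sigma$. If $|k|_o\le c_1\sigma^3$, then $B(x,\sigma/4)$ contains a $kg$-coincidence of height at least $\sigma/2$.
\end{lemma}

\begin{proof}
Take $g$ to be the identity. Since $\eps\le\sigma^3/1000$, for small $c_1$ we have
\begin{equation}\label{eq:margin}
\Big(1-\frac{\sigma^2}{10}\Big)\frac\sigma4+\eps+C|k|_o\le\frac\sigma4.
\end{equation}
If $x$ is of the second kind, then \eqref{eq:contract} and \eqref{eq:margin} show that $F^{-1}\pi_Yk^{-1}$ maps $B(x,\sigma/4)$ into itself. A Brouwer fixed point is the required coincidence.

Suppose that $x$ is of the first kind. Let $A$ be the closed $\sigma$-neighborhood of $X$, and put $p=\pi_AFx$. Then $\pi_Xp=x$ and $d(p,X)=\sigma$. By \eqref{eq:contract}, Lemma~\ref{lem:far}, and \eqref{eq:margin}, the map $\pi_AkF\pi_X$ sends $B(p,\sigma/4)$ into itself. Let $q$ be a fixed point, and put $x'=\pi_Xq\in B(x,\sigma/4)$. Since $\pi_X\pi_A=\pi_X$, we have $\pi_X(kFx')=x'$. The height of $x'$ is at least $d(q,X)\ge\sigma/2$.
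\end{proof}

\begin{corollary}\label{cor:three}
There is an absolute constant $C_1$ with the following property. Let $o\in X$, $g\in G$, and $C_1\eps^{1/54}\le\sigma\le1$. Then $B(o,110)$ does not contain three $g$-coincidences whose heights and mutual distances are all at least $\sigma$.
\end{corollary}

\begin{proof}
Since $\dim G=6$, the set $\{|k|_o\le c_1\sigma^3\}$ has measure at least $c\sigma^{18}$. If $C_1$ is large, Lemma~\ref{lem:haar} shows that it contains a $k$ with $kg$ regular. Lemma~\ref{lem:persist} would then give three $kg$-coincidences at mutual distances at least $\sigma/2>\tau$, contrary to Proposition~\ref{prop:two}.
\end{proof}

\subsection{Producing three coincidences}

\begin{proposition}\label{prop:dist}
There is a number $\delta=C\eps^{1/1296}$ such that $|d(Fx_1,Fx_2)-d(x_1,x_2)|\le\delta$ whenever $x_1,x_2\in\partial X$ and one of these two distances is at most $100$.
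\end{proposition}

\begin{proof}
The hypotheses are symmetric in $X$ and $Y$, so assume $d(x_1,x_2)\le100$. Put
\[
o=x_1,\qquad\Delta=\min\{1,|d(Fx_1,Fx_2)-d(x_1,x_2)|\},
\]
\[
b=c_2\Delta,\qquad\sigma=c_3b^8,\qquad\sigma'=c_4\sigma^3,
\]
where $c_2,c_3,c_4$ are small absolute constants. We assume that $\sigma'\ge C_1\eps^{1/54}$ and contradict Corollary~\ref{cor:three}. This gives $\Delta^{24}\le C\eps^{1/54}$, which is the assertion.

\smallskip\noindent\textbf{Step 1. Choice of three points.}
If $X\subset B(x_2,8b)$, then Lemma~\ref{lem:count}(1) bounds both distances by $Cb+\eps<\Delta$, which is impossible. A compact component of $\partial X$ is open and closed in $\Sigma_X$, hence equal to it. Consequently, some path in $\partial X\cap B(x_2,8b)$ joins $x_2$ to the boundary of this ball. The path has $d_X$-diameter at most $Cb$, and it cannot be covered by two balls of radius $b$. Moving $x_2$ along it and choosing $x_3$ on it, we arrange that
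\begin{equation}\label{eq:triple}
d(x_i,x_j)\ge b\quad(i\ne j),\qquad|d(Fx_1,Fx_2)-d(x_1,x_2)|\ge2b,\qquad x_i\in B(o,101).
\end{equation}

\smallskip\noindent\textbf{Step 2. Making them coincidences.}
Choose outward normal rays $a_i$ of $X$ at $x_i$ and $a_i'$ of $Y$ at $Fx_i$. Write $t^\pm=\max\{\pm t,0\}$, and define
\[
\psi_{ij}(t_i,t_j)=d\big(a_i(t_i^+),a_j(t_j^+)\big)-d\big(a_i'(t_i^-),a_j'(t_j^-)\big).
\]
This function is $1$-Lipschitz in each variable. Normal rays at distinct points have distinct ideal endpoints, so $\psi_{ij}-(t_i+t_j)$ is bounded, with a bound depending on the rays. Thus $(\psi_{12},\psi_{13},\psi_{23})$ is a bounded continuous perturbation of a linear automorphism of $\R^3$. By Brouwer's theorem it has a zero $(t_1,t_2,t_3)$.

The two triples of points are then congruent. Any triple lies in a plane, so the congruence can be realized by some $g\in G$. That is, $ga_i'(t_i^-)=a_i(t_i^+)$ for all $i$, and $x_i$ is a $g$-coincidence of height $|t_i|$. By \eqref{eq:triple}, $|t_1|+|t_2|\ge2b$. Relabel the points so that $|t_1|\ge|t_2|\ge|t_3|$. Then $|t_1|\ge b$.

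\smallskip\noindent\textbf{Step 3. Raising the small heights.}

\emph{Case 1: $|t_2|\ge\sigma$.} If $|t_3|\ge\sigma'$, we already contradict Corollary~\ref{cor:three}. Otherwise, choose $k\in G$ with $kgFx_3=a_3(\sigma')$ and $|k|_o\le C\sigma'\le c_1\sigma^3$. Then $x_3$ is a $kg$-coincidence of height $\sigma'$. Lemma~\ref{lem:persist} supplies two more near $x_1$ and $x_2$, of height at least $\sigma/2$. This is again a contradiction.

\emph{Case 2: $|t_2|<\sigma$.} Then $|\psi_{23}(0,0)|<2\sigma$. By \eqref{eq:push}, there are $s,s'\in[\sigma,C\sqrt\sigma]$ such that
\begin{align*}
d(a_2(s),x_3)-d(x_2,x_3)&=3\sigma,\\
d(Fx_2,a_3'(s'))-d(Fx_2,Fx_3)&=3\sigma+\psi_{23}(0,0).
\end{align*}
The segments $[gFx_2,ga_3'(s')]$ and $[a_2(s),x_3]$ have the same length, which is at least $b$. Their corresponding endpoints are within $C\sqrt\sigma$ of each other. Hence some $k\in G$ with $|k|_o\le C\sqrt\sigma/b\le c_1b^3$ maps the first segment to the second. Now $x_2$ and $x_3$ are $kg$-coincidences of heights $s$ and $s'$. Lemma~\ref{lem:persist} supplies a third in $B(x_1,b/4)$, of height at least $b/2$. This contradiction completes the proof.
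\end{proof}

This proves Theorem~\ref{thm:holder}(1).

\section{Local approximation by isometries}\label{sec:local}

\subsection{Approximation near one point}

We first check that an isometry approximating $F$ can be chosen to respect the two sides of the surface.

\begin{lemma}\label{lem:sides}
Let $x\in\partial X$, $\rho\in\{2,20\}$, and $\delta\le t\le c$. Let $h$ be an isometry of $\HH$ such that $d(hz,Fz)\le t$ for $z\in\partial X\cap B(x,\rho+2)$.
\begin{enumerate}
\item If $h\in G$, then $h^{-1}Y\cap B(x,\rho)$ lies within distance $t$ of $X$.
\item If $h\notin G$, then $\partial X\cap B(x,\rho)$ lies within distance $Ct$ of a plane.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y'=h^{-1}Y$, $F'=h^{-1}F$, and $W=\partial X\cap\Int B(x,\rho+2)$. By Proposition~\ref{prop:dist}, the set $F'(\partial X\setminus W)$ misses $B(x,\rho)$. Let $U=\{z\in B(x,\rho):d(z,\partial X)>t\}$, and take $z_1,z_2\in U$.

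The geodesic homotopy from the inclusion of $W$ to $F'|_W$ avoids $z_1$ and $z_2$, and the preimage of $[z_1,z_2]$ under it is compact. So it preserves the intersection number with this segment. At the start that number is $1_X(z_1)-1_X(z_2)$. At the end it is $\pm(1_{Y'}(z_1)-1_{Y'}(z_2))$, with the plus sign exactly when $h\in G$. Therefore $1_X-1_{Y'}$ is constant on $U$ in case (1), and $1_X+1_{Y'}$ is constant on $U$ in case (2).

The points at distance $1$ along outward normal rays of $X$ at $x$, and of $Y'$ at $F'x$, belong to $U$. Thus $U$ contains a point outside $X$ and a point outside $Y'$. In case (1) the constant must be $0$, which proves the claim.

In case (2) the constant is $0$ or $1$. If it is $0$, the convex set $X\cap B(x,\rho)$ has inradius at most $t$. It then lies within $Ct$ of a plane, by the comparability of inradius and minimal width in the Klein model.

Suppose that the constant is $1$. Let $H$ and $H'$ be open half-spaces disjoint from $X$ and $Y'$, with $x\in\partial H$ and $F'x\in\partial H'$. The set $H\cap H'\cap B(x,\rho)$ misses $U$, so it lies within $t$ of $\partial H$. This forces the inner normals of $H$ and $H'$ near $x$ to be opposite up to an angle $Ct$. The set $\partial X\cap B(x,\rho)$ avoids $H$ and lies within $t$ of the complement of $H'$. Hence it lies within $Ct$ of $\partial H$.
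\end{proof}

\begin{lemma}\label{lem:local}
There is a number $\beta=C\delta^{1/4}$ such that for each $x\in\partial X$, some $h_x\in G$ satisfies $d(h_xz,Fz)\le\beta$ for all $z\in\partial X\cap B(x,20)$.
\end{lemma}

\begin{proof}
We use a theorem of Alestalo, Trotsenko, and V\"ais\"al\"a \cite{ATV}: if a map from a compact subset of $\R^3$ of diameter at most $R$ into $\R^3$ changes distances by at most $t\le R$, then it is within $C\sqrt{tR}$ of an isometry.

In the hyperboloid model, move both $x$ and $Fx$ to $(1,0,0,0)$. The spatial parts $P(z)\in\R^3$ satisfy
\[
|P(z)-P(z')|^2=2\cosh d(z,z')-2+\big(\cosh d(x,z)-\cosh d(x,z')\big)^2.
\]
By Proposition~\ref{prop:dist}, the map $P(z)\mapsto P(Fz)$, for $z\in\partial X\cap B(x,22)$, changes distances by at most $C\sqrt\delta$. It fixes $0$, so it is within $C\delta^{1/4}$ of an orthogonal map. This gives a hyperbolic isometry approximating $F$. If it reverses orientation, precompose it with the reflection in the plane provided by Lemma~\ref{lem:sides}(2).
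\end{proof}

\subsection{Thin necks}

For $x\in\partial X$, let $\ell_x$ be a geodesic realizing $w(x)$. Every segment in $X$ of length at least $1$ that starts at $x$ makes an angle at most $Cw(x)$ with $\ell_x$. It follows that
\begin{equation}\label{eq:flare}
d(z,\ell_x)\le Ce^{d(x,z)}w(x)\quad(z\in X),\qquad w(x')\le Ce^{d(x,x')}w(x)\quad(x'\in\partial X).
\end{equation}

We claim that
\begin{equation}\label{eq:thick}
|h_x^{-1}h_{x'}|_x\le C\beta/w(x)^2\qquad\text{if }d(x,x')\le10.
\end{equation}
Indeed, $\partial X\cap B(x,1)$ does not lie in the tube of radius $w(x)/4$ about any geodesic through $x$. Otherwise the rest of $B(x,1)$, which is connected and contains points outside $X$, would miss $X$, contrary to the definition of $w(x)$. So there are $z_1,z_2\in\partial X\cap B(x,1)$ such that $z_1$ is at distance at least $w(x)/4$ from $x$, and $z_2$ is at distance at least $w(x)/4$ from the geodesic $xz_1$. The element $h_x^{-1}h_{x'}\in G$ moves each of $x,z_1,z_2$ by at most $2\beta$. This gives \eqref{eq:thick}.

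Let $N\subset\partial X$ be a maximal $1$-separated set for the ambient metric $d$.

\begin{proposition}\label{prop:family}
Let $\eta_0=C/\log(1/\eps)$. There are $\tilde h_x\in G$, for $x\in N$, such that
\begin{align}
d(\tilde h_xz,Fz)&\le\eta_0&&\text{for }z\in\partial X\cap B(x,20),\label{eq:fam1}\\
|\tilde h_x^{-1}\tilde h_{x'}|_x&\le\eta_0&&\text{for }x'\in N\cap B(x,10).\label{eq:fam2}
\end{align}
If $w\ge w_0$ on $\partial X$, then one can take $\eta_0=C\beta/w_0^2$ instead.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{eq:thick}, with $\tilde h_x=h_x$. In general, put $r=\beta^{1/8}$. Call $x\in N$ \emph{thin} if $w(x)\le r$, and \emph{very thin} if $w(x)\le r^2$.

\smallskip\noindent\textbf{Step 1. Chains.}
Let $x$ be thin. By \eqref{eq:flare}, the set $X\cap B(x,30)$ lies within $Cr$ of $\ell_x$. Projection to $\ell_x$ therefore orders $N\cap B(x,20)$ linearly. Call the points adjacent to $x$ in this order its \emph{neighbors}. Consecutive points are at most $3$ apart, because the midpoint of the segment joining them is within $Cr$ of $\partial X$ and hence within $1+Cr$ of $N$.

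The axes of two thin points at distance at most $20$ are $Cr$-close near those points, so their orders agree up to reversal. In particular, the neighbor relation is symmetric on thin points, and it defines a graph of valence at most two. Call the components of this graph \emph{chains}. A chain spans a broken geodesic with edges of length at least $1$ and bending angles at most $Cr$. It is thus an embedded quasigeodesic, finite or infinite. A non-thin neighbor of an end of a chain is called an \emph{anchor}, and we count the edge leading to it as an edge of the chain.

Call a chain a \emph{neck} if it contains a very thin point. By \eqref{eq:flare}, a neck with an anchor has at least $c\log(1/r)$ edges.

\smallskip\noindent\textbf{Step 2. Spreading the twist.}
Outside the necks, put $\tilde h_x=h_x$. Orient each neck. For $x$ in a neck, put $\tilde h_x=h_xR_x(\theta_x)$, where $R_x(\theta)$ is the rotation through $\theta$ about the oriented geodesic $\ell_x$. For every choice of the angles $\theta_x$, inequality \eqref{eq:fam1} holds with bound $\beta+Cr$. We set $\theta=0$ at the anchors.

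Let $xx'$ be an oriented edge of a neck. The isometry $h_x^{-1}h_{x'}$ moves both $x$ and $x'$ by at most $2\beta$. Hence it is $C\beta$-close, as measured by $|\cdot|_x$, to a rotation about the geodesic $xx'$ through some angle $\omega_{xx'}$. It follows that $\tilde h_x^{-1}\tilde h_{x'}$ is $Cr$-close to the rotation about this geodesic through
\begin{equation}\label{eq:angle}
\omega_{xx'}+\theta_{x'}-\theta_x\pmod{2\pi}.
\end{equation}
If the neck has at most one anchor, choose the $\theta_x$ successively so that all the angles \eqref{eq:angle} vanish. If it has two anchors and $m$ edges, represent $\sum\omega_{xx'}$ modulo $2\pi$ by $\omega\in[-\pi,\pi]$, and make all the angles \eqref{eq:angle} equal to $\omega/m$. In both cases,
\[
|\tilde h_x^{-1}\tilde h_{x'}|_x\le\frac{C}{\log(1/r)}\le\frac{C}{\log(1/\eps)}
\]
on every edge of the neck.

\smallskip\noindent\textbf{Step 3. General pairs.}
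Let $x,x'\in N$ with $d(x,x')\le10$. If neither lies in a neck, then \eqref{eq:thick} gives the bound $C\beta/r^4=C\sqrt\beta$. If one of them lies in a neck, they are joined by boundedly many consecutive points in the order along its axis. Each consecutive pair is either an edge of a neck or a pair of points outside the necks. This proves \eqref{eq:fam2}.
\end{proof}

\subsection{Interpolation}

\begin{lemma}\label{lem:interp}
Let $A\subset\HH$ be closed, and let $N\subset A$ be a locally finite set such that every point of $A$ is within distance $1$ of $N$. Suppose that elements $g_y\in G$, for $y\in N$, satisfy $|g_y^{-1}g_{y'}|_y\le t\le c$ whenever $d(y,y')\le10$. Then there is a map $g:A\to G$ such that
\begin{align*}
|g_y^{-1}g(x)|_x&\le Ct&&\text{if }d(x,y)\le1,\\
|g(x)^{-1}g(x')|_x&\le Ct\,d(x,x')&&\text{if }d(x,x')\le2.
\end{align*}
The construction commutes with isometries of the source and of the target.
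\end{lemma}

\begin{proof}
Let $V_y$ be the Voronoi cell of $y$, and put $\chi_y(x)=\vol(B(x,1)\cap V_y)/\vol B(x,1)$. Then $\sum_y\chi_y=1$ and $\sum_y|\chi_y(x)-\chi_y(x')|\le Cd(x,x')$. For $x\in A$, we have $\chi_y(x)=0$ unless $d(x,y)\le3$.

Fix $x\in A$. Use isometries of the source and target to make $x$ the point fixed by $\mathrm{SU}(2)$, and to make $g_{y_0}$ the identity for one $y_0\in N\cap B(x,1)$. The $g_y$ with $d(x,y)\le5$ then have unique lifts to $\mathrm{SL}_2(\mathbb C)$ within $Ct$ of the identity matrix. Define $g(x)$ to be the M\"obius transformation with matrix $\sum_y\chi_y(x)g_y$. Other choices change the lifts only by a common sign, so $g$ is well defined. The same lifts compute $g(x')$ for $d(x,x')\le2$, and both estimates follow from the properties of the $\chi_y$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The quasiconformal map at infinity}

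Let $\eta_0$ be either of the two quantities in Proposition~\ref{prop:family}. Under the hypotheses of the main theorems it is small. Lemma~\ref{lem:interp}, applied to the $\tilde h_x$, gives a map $g:\partial X\to G$ such that
\begin{equation}\label{eq:g}
\begin{aligned}
d(g(x)z,Fz)&\le C\eta_0&&\text{for }z\in\partial X\cap B(x,4),\\
|g(x)^{-1}g(x')|_x&\le C\eta_0\,d(x,x')&&\text{for }d(x,x')\le2.
\end{aligned}
\end{equation}
Define
\[
\varphi(\xi)=g(\pi_X\xi)\,\xi\qquad\text{for }\xi\in\Omega_X.
\]

\begin{proposition}\label{prop:phi}
The map $\varphi$ extends to a $(1+C\eta_0)$-quasiconformal homeomorphism of $\Sp$ that maps $X^\infty$ onto $Y^\infty$ and agrees with $F$ on $\Lambda$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Local distortion.}
Let $\xi\in\Omega_X$ and $x=\pi_X\xi$, and place $x$ at the center of the ball. Let $V_\xi$ be the spherical disk of radius $c$ about $\xi$. A point at distance $T$ from $x$ in a direction belonging to $V_\xi$ is at distance at least $T-C$ from $X$, as one sees from the supporting plane perpendicular to $[x,\xi)$. Letting $T\to\infty$ in \eqref{eq:speed} shows that $\pi_X$ is $C$-Lipschitz on $V_\xi$. For small $c$ it maps $V_\xi$ into $B(x,1)$.

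By \eqref{eq:g}, the M\"obius transformation $m(\zeta)=g(x)^{-1}g(\pi_X\zeta)$ is $C\eta_0$-close to the identity, and it is $C\eta_0$-Lipschitz as a function of $\zeta\in V_\xi$. Since $g(x)^{-1}\varphi(\zeta)=m(\zeta)\zeta$, we conclude that
\begin{equation}\label{eq:near}
g(x)^{-1}\varphi-\mathrm{id}:V_\xi\to\R^3\quad\text{is $C\eta_0$-Lipschitz and vanishes at $\xi$.}
\end{equation}
Thus $\varphi$ is injective, orientation-preserving, and $(1+C\eta_0)$-quasiconformal on $V_\xi$.

\smallskip\noindent\textbf{Step 2. An angle estimate.}
Let $y\in Y\cup Y^\infty$ be at distance at least $1$ from $Fx$. Let $y_1\in Y$ be the point at distance $1$ from $Fx$ in the direction of $y$. By Lemma~\ref{lem:sides}(1), the point $g(x)^{-1}y_1$ is within $C\eta_0$ of $X$. The body $X$ lies behind the plane through $x$ perpendicular to $[x,\xi)$. Hence
\begin{equation}\label{eq:obtuse}
\angle_{Fx}\big(y,\varphi(\xi)\big)\ge\frac\pi2-C\eta_0.
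\end{equation}
In particular, $\varphi(\xi)\notin Y^\infty$.

\smallskip\noindent\textbf{Step 3. Injectivity and continuity.}
Suppose that $\varphi(\xi)=\varphi(\xi')$, and put $x'=\pi_X\xi'$. If $d(Fx,Fx')\ge1$, then the triangle with vertices $Fx$, $Fx'$, $\varphi(\xi)$ has both base angles at least $\pi/2-C\eta_0$. This is impossible, because the base angles of a triangle with an ideal vertex and base at least $1$ cannot both be close to $\pi/2$. So $d(x,x')\le2$ by Proposition~\ref{prop:dist}. Now \eqref{eq:g} and $\xi=g(x)^{-1}g(x')\xi'$ give $\xi'\in V_\xi$, and therefore $\xi'=\xi$.

Set $\varphi=F$ on $X^\infty$. If $\xi_n\in\Omega_X$ tends to $\xi\in X^\infty$, then $F\pi_X\xi_n\to F\xi$. Applying \eqref{eq:obtuse} with a fixed $y\in Y$ shows that $\varphi(\xi_n)\to F\xi$ as well. Thus $\varphi$ is a continuous injection of $\Sp$ into itself, hence a homeomorphism.

\smallskip\noindent\textbf{Step 4. Removing the ideal boundary.}
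In case (B) we use Rickman's gluing argument \cite{Ric}. On $\Omega_X$, the Dirichlet energy of $\varphi$ is bounded by a constant times the area of the image, so it is finite. The $\R^3$-valued function $\varphi-f$ is continuous on $\Sp$, belongs to $W^{1,2}(\Omega_X)$, and vanishes on $X^\infty$. Such a function belongs to $W^{1,2}(\Sp)$. Hence $\varphi\in W^{1,2}(\Sp)$. Since $X^\infty$ has zero area, $\varphi$ is $(1+C\eta_0)$-quasiconformal.

In case (A) we use Sibner's reflection argument \cite{Sib}. Extend the Beltrami coefficient of $\varphi|_{\Omega_X}$ invariantly under the group generated by the reflections in the circles $\partial D_j$, and by zero off the orbit of $\Omega_X$. A solution $\psi$ of the Beltrami equation is $(1+C\eta_0)$-quasiconformal. It conjugates these reflections to anticonformal involutions, so $\psi(\Omega_X)$ is a circle domain. Then $\varphi\psi^{-1}$ is a conformal map between countably connected circle domains. By the theorem of He and Schramm \cite{HS}, such a map is M\"obius. This gives the required extension of $\varphi|_{\Omega_X}$, which we use in place of the earlier one inside the disks.
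\end{proof}

\subsection{The ambient map}

\begin{proof}[Proof of Theorems~\ref{thm:main}(1) and~\ref{thm:holder}(2)]
Let $N'$ be a maximal $1$-separated subset of $\HH$. For $y\in N'$, choose three ideal points at mutual visual angles $2\pi/3$ from $y$, and let $k_y\in G$ agree with $\varphi$ at these points. By Theorem~\ref{thm:teich}, the map $k_y^{-1}\varphi$ is $C\eta_0$-close to the identity in the visual metric from $y$. Consequently, $|k_y^{-1}k_{y'}|_y\le C\eta_0$ whenever $d(y,y')\le10$. Let $k:\HH\to G$ be given by Lemma~\ref{lem:interp}. For every $p$, the map $k(p)^{-1}\varphi$ is $C\eta_0$-close to the identity as seen from $p$. Define
\[
\Phi(p)=k(p)\,p.
\]
If $d(p,p')\le1$, then $k(p)^{-1}\Phi(p')$ is within $C\eta_0d(p,p')$ of $p'$. So $\Phi$ is locally $(1+C\eta_0)$-bi-Lipschitz. By invariance of domain and completeness, it is a covering map of $\HH$. It is therefore a $(1+C\eta_0)$-bi-Lipschitz homeomorphism.

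Let $x\in\partial X$, and choose $\xi\in\Omega_X$ with $\pi_X\xi=x$. By \eqref{eq:near}, both $g(x)^{-1}\varphi$ and $k(x)^{-1}\varphi$ are $C\eta_0$-close to the identity on the disk $V_\xi$, whose radius is an absolute constant. Hence $|g(x)^{-1}k(x)|_x\le C\eta_0$, and \eqref{eq:g} gives $d(\Phi x,Fx)\le C\eta_0$.

Finally, if $p\to\xi\in\Sp$, choose geodesics through $p$ whose endpoints $\zeta,\zeta'$ tend to $\xi$. The point $\Phi(p)$ is within bounded distance of the geodesic joining $\varphi(\zeta)$ to $\varphi(\zeta')$, so $\Phi(p)\to\varphi(\xi)$. Thus $\Phi$ extends to $\varphi$. Since $\beta=C\eps^{1/5184}$, the two choices of $\eta_0$ give the two theorems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $r=c\eps$, and let $X=Y$ be the convex hull of the two disks $\{|z|\le r\}$ and $\{|z|\ge1/r\}$. In the Klein model, $X$ is the part of the ball inside a round cylinder about the $x_3$-axis, whose radius is comparable to $r$. Let $F$ rotate each horizontal circle of $\partial X$ through an angle that is $0$ for $x_3\le0$, is $2\pi x_3$ for $0\le x_3\le\frac12$, and is $\pi$ for $x_3\ge\frac12$. The circles in the middle range have length at most $Cr$. So $F$ is $(1+\eps)$-bi-Lipschitz if $c$ is small, and it satisfies (A).

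Let $\Phi$ be an $L$-bi-Lipschitz homeomorphism at bounded distance from $F$. Its inner and outer dilatations are at most $L^4$, and by \cite{Geh} its boundary map is $L^4$-quasiconformal. This map fixes $r$ and $-r$, and it interchanges $1/r$ and $-1/r$. It therefore changes a cross-ratio of these four points from
\[
-\frac{4r^2}{(1-r^2)^2}\qquad\text{to}\qquad\frac{4r^2}{(1+r^2)^2}.
\]
Both numbers are real, so we may assume that the map preserves orientation. Near $0$, the hyperbolic density of $\mathbb C\setminus\{0,1\}$ is comparable to $1/(|z|\log(1/|z|))$. The two numbers are thus at hyperbolic distance at least $c/\log(1/r)$. Theorem~\ref{thm:teich} gives $4\log L\ge c/\log(1/r)$, as required.
\end{proof}

\subsection{Convex cores and quasicircles}

Suppose that $X$ is the convex hull of $X^\infty$ and that $w(x)\le c$. As seen from $x$, the set $X^\infty$ lies in two disks of radius $Cw(x)$ about the endpoints of $\ell_x$. It meets both, since $x$ belongs to its convex hull. This gives a splitting
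\begin{equation}\label{eq:split}
X^\infty=\Lambda_+\sqcup\Lambda_-
\end{equation}
into nonempty closed sets of small visual diameter. In particular, if $X^\infty$ is connected, then $w>c$ everywhere on $\partial X$.

\begin{proof}[Proof of Corollary~\ref{cor:qc}]
By \cite{EM}, each component of $\partial C(J)$ is mapped onto the facing component of $\Sp\setminus J$ by a quasiconformal map that extends to the identity on $J$. The same holds for $J'$. So the given map $J\to J'$ is the boundary map of a quasiconformal map between quasidisks, and it extends to $\Sp$ by quasiconformal reflection. Quasicircles have zero area, so (B) holds. Since $J$ is connected, Proposition~\ref{prop:phi} applies with $\eta_0=C\eps^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klein}]
Write $M=\HH/\Gamma$ and $M'=\HH/\Gamma'$, and let $X$ and $Y$ be the convex hulls of the limit sets. The given homeomorphism lifts to a quasi-isometry $X\to Y$ that is equivariant for an isomorphism $\rho:\Gamma\to\Gamma'$. Its restriction $F$ to $\partial X$ is a local $\eps$-isometry, and it extends continuously to the equivariant homeomorphism of the limit sets. By Marden's isomorphism theorem \cite{Mar}, this homeomorphism is the restriction of a quasiconformal map. The limit set has zero area by Ahlfors's theorem \cite{Ahl2}. Thus (B) holds.

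If $\partial C(M)$ is incompressible, then the limit set is connected, and we may take $\eta_0=C\eps^\alpha$. It remains to make the construction of $\Phi$ equivariant.

Let $N$ be the preimage of a maximal subset of $\partial C(M)$ that is $1$-separated in $M$. Then $N$ is invariant and locally finite, and every point of $\partial X$ is within distance $1$ of $N$. Two of its points at distance less than $1$ lie in the same orbit. The proof of Proposition~\ref{prop:family} used separation only within bounded distance of thin points, where $w\le Cr$. So it suffices to show that $d(x,\gamma x)\ge1$ whenever $w(x)\le c$ and $\gamma\in\Gamma\setminus\{1\}$.

Suppose that $d(x,\gamma x)<1$. Then $\gamma$ has bounded distortion in the visual metric from $x$, so it permutes the two sets in \eqref{eq:split}. The limit set is perfect, so each of them is an infinite closed set invariant under the loxodromic element $\gamma^2$. Each must then contain the attracting fixed point of $\gamma^2$, which is absurd.

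The group $\Gamma$ permutes the chains. No chain is infinite in both directions. Otherwise, by connectedness, $X$ would lie within $Cr$ of the corresponding quasigeodesic, and the limit set would have two points. Since $\Gamma$ is torsion-free and acts freely, every chain therefore has trivial stabilizer.

Choose $h_x$ and $\ell_x$ on representatives of the orbits in $N$. Choose the orientations and the angles $\theta_x$ on representatives of the orbits of necks. Extend all these choices equivariantly. Then $\tilde h_{\gamma x}=\rho(\gamma)\tilde h_x\gamma^{-1}$, and Lemma~\ref{lem:interp} shows that $\varphi$ is equivariant.

Finally, let $N'$ be the preimage of a maximal $1$-separated subset of $M$, and choose the triples defining the $k_y$ equivariantly. Lemma~\ref{lem:interp} does not require $N'$ to be separated. The resulting map satisfies $\Phi\gamma=\rho(\gamma)\Phi$, and it descends to the required homeomorphism $M\to M'$.
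\end{proof}

\end{document}
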